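\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\spec}{\operatorname{spec}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\title[A zero--one law for polynomial frequencies]
{A zero--one law for the convergence of trigonometric series with polynomial frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Our aim is to extend Zygmund's zero--one law for lacunary series to polynomial frequencies. We show that for $P\in\ZZ[x]$ of degree at least two, and for arbitrary coefficients, the series $\sum (a_n\cos 2\pi P(n)t+b_n\sin 2\pi P(n)t)$ either converges almost everywhere or diverges almost everywhere. For $P(n)=n^2$ this would follow from Rudin's $\Lambda(p)$ conjecture, which we do not use. The proof rests on a pointwise observability estimate from any set of positive measure. It holds for all spectra which miss a fixed proportion of the residue classes modulo infinitely many primes. We also show that the weaker assumption of zero Buck density is not enough.
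\end{abstract}

\maketitle

\section{Introduction}
\label{in}

This note concerns the extent to which a trigonometric series with gaps is governed by its behaviour on a set of positive measure. For Hadamard gaps the answer is classical \cite[Chapter V]{Zy}: convergence on such a set forces convergence almost everywhere, and convergence to zero forces the coefficients to vanish. The inequality behind these facts holds for all $\Lambda(p)$ sets with $p>2$ (see \cite{Mi,HJ}, and \cite{Na} for quantitative results).

Here we consider polynomial frequencies, for which that inequality is not available. Rudin's conjecture that the squares form a $\Lambda(p)$ set for $p<4$ is, to our knowledge, open for every $p$ (see \cite{Ru,CG}). We replace norm estimates by congruences and obtain the zero--one law unconditionally, for all non-linear polynomials.

To state the results, put
\[
\TT=\RR/\ZZ,\qquad e(t)=e^{2\pi i t},\qquad \spec f=\{n\in\ZZ:\widehat f(n)\ne0\}.
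\]
For $\Lambda\subset\ZZ$ let $\Lambda_q$ be the image of $\Lambda$ in $\ZZ_q=\ZZ/q\ZZ$. We call $\Lambda$ \emph{sifted} if there exists $c>0$ such that
\begin{equation}
\label{eq:sift}
|\Lambda_p|\le(1-c)p\quad\text{for infinitely many primes } p,
\end{equation}
and \emph{admissible} if it is a finite union of sifted sets. If $P\in\ZZ[x]$ has degree at least two, then $P(\ZZ)$ is sifted (Lemma \ref{l:poly}). Hence $P(\ZZ)\cup(-P(\ZZ))$ is admissible, and so is every set within a bounded distance of it.

\begin{thm}
\label{th:01}
Let $\Lambda$ be admissible and let $(f_N)$ be any sequence of trigonometric polynomials with $\spec f_N\subset\Lambda$. Then each of the sets
\[
\{t: f_N(t)\text{ converges}\},\qquad \{t: \sup_N|f_N(t)|<\infty\},\qquad \{t: f_N(t)\to0\}
\]
has measure $0$ or $1$. In particular, a series with frequencies in $\Lambda$, taken in any order, converges almost everywhere as soon as it converges on a set of positive measure.
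\end{thm}

For the squares, and for all even powers, this leads to Zygmund's uniqueness theorem for series. The series is not assumed to be a Fourier series.

\begin{thm}
\label{th:null}
Let $k\ge2$ be even. If
\[
a_0+\sum_{n\ge1}\big(a_ne(n^kt)+b_ne(-n^kt)\big)
\]
converges to zero on a set of positive measure, then all its coefficients vanish.
\end{thm}

In \S\ref{pr} we derive both theorems from a pointwise observability estimate. For a measurable set $E\subset\TT$ and an integer $Q\ge1$ put
\begin{equation}
\label{eq:S}
S^E_Qf(t):=\sum_{k\in\ZZ_Q}(\one_E|f|)(t+k/Q).
\end{equation}

\begin{thm}
\label{th:obs}
Let $\Lambda$ be admissible, $|E|>0$ and $\varepsilon>0$. There exist $Q$, $C$ and a measurable set $G\subset\TT$ with $|G|>1-\varepsilon$ such that, for every trigonometric polynomial $f$ with $\spec f\subset\Lambda$,
\begin{equation}
\label{eq:obs}
|f(t)|\le C\,S^E_Qf(t),\qquad t\in G.
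\end{equation}
Consequently $\|f\|_{L^s(G)}\le CQ\|f\|_{L^s(E)}$ for $1\le s\le\infty$.
\end{thm}

By the Chinese remainder theorem, admissible sets have zero Buck density:
\begin{equation}
\label{eq:buck}
\inf_q|\Lambda_q|/q=0.
\end{equation}
One might expect \eqref{eq:buck} to be the right hypothesis. The last result, proved in the appendix, shows that it is not.

\begin{thm}
\label{th:ex}
There is a measurable set $A\subset\TT$ with $0<|A|<1$ such that $\Lambda=\spec\one_A$ satisfies \eqref{eq:buck}. For this $\Lambda$ the conclusions of Theorems \ref{th:01} and \ref{th:obs} are false.
\end{thm}

\medskip\noindent
{\bf Remarks.} 1. We do not prove that convergence on a set of positive measure implies square summability of the coefficients, and we do not settle Rudin's conjecture. Proposition \ref{p:L2} shows that, for admissible sets, one can take $G=\TT$ in the $L^2$ estimate for all $E$ exactly when $\Lambda$ is a $\Lambda(2)$ set. That fails for some sifted sets. For instance, $\{j\,(2^i)!:1\le j\le i,\ i\ge1\}$ meets $O(\log^2p)$ classes modulo $p$ and contains arbitrarily long arithmetic progressions.

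\noindent
2. Congruences have long been used for series with gaps. Meyer \cite{Me} used them to extend the theorem of F.~and M.~Riesz on absolute continuity, and Aleksandrov \cite{Al} to rule out pseudocontinuation. Some arithmetic input is needed here too. Kozma and Olevskii \cite{KO} found a spectrum $\{\pm n^2+o(n)\}$ on which every measurable function is the almost everywhere sum of a series. The third assertion of Theorem \ref{th:01} fails for that spectrum. For indicator functions on $\RR$ with spectrum of density zero, see Nazarov--Olevskii \cite{NO}.

\noindent
3. The proof combines three known devices. Sampling on cosets of discrete subgroups is in the spirit of Benedicks \cite{Be}. Reduction modulo $1-e(1/p)$ comes from proofs of Chebotarev's theorem on the minors of the Fourier matrix \cite{Fr,Ta}. Counting the zeros of a determinant of shifted polynomials is the folded Wronskian method of Guruswami--Kopparty \cite{GK}. Chebotarev's theorem alone handles sets with $|E|>1-c$. To reach every $E$ we use a second modulus, which makes the problem vector valued.

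\section{Discrete uniqueness}
\label{di}

We first prove a uniqueness statement on a finite group. Let $p$ be a prime and let $q$ be coprime to $p$. Take
\[
S\subset\ZZ_q,\quad |S|\le r\le q,\qquad S'\subset\ZZ_p,\quad |S'|\le D\le p,
\]
and let $V(S,S')$ be the space of functions on $\ZZ_q\times\ZZ_p$ spanned by
\[
(a,j)\mapsto e(sa/q+s'j/p),\qquad s\in S,\ s'\in S'.
\]
For $Z\subset\ZZ_q\times\ZZ_p$ define
\[
Z^\circ:=\{(a,j):(a,j+i)\in Z\text{ for }0\le i<r\}.
\]

\begin{prop}
\label{p:disc}
Let $A_1,\dots,A_M$ be a partition of $\ZZ_p$, and let each of the sets $I_1,\dots,I_M\subset\ZZ_q$ consist of $r$ consecutive residues. Assume that
\begin{equation}
\label{eq:hyp}
\sum_{m=1}^M\max_{a\in I_m}\#\{j\in A_m:(a,j)\notin Z^\circ\}\le p-D.
\end{equation}
Then the only element of $V(S,S')$ which vanishes on $Z$ is zero.
\end{prop}

We argue by contradiction and suppose that $0\ne F\in V(S,S')$ vanishes on $Z$. From $F$ we will construct a non-zero polynomial with more zeros than its degree allows.

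\subsection{Reduction modulo $p$}

Vanishing on $Z$ is a homogeneous linear system for the coefficients of $F$, with entries in $K=\QQ(e(1/pq))$. Hence we may assume that $F$ takes values in $K$.

Let $\mathcal O$ be the localization of the ring of integers of $K$ at a prime ideal above $p$. It is a discrete valuation ring, and its residue field $\FF$ has characteristic $p$. After dividing $F$ by one of its values of minimal valuation, we may assume that $F$ takes values in $\mathcal O$ and that one value is $1$. Its reduction
\[
\overline F:\ZZ_q\times\ZZ_p\to\FF
\]
is then non-zero and vanishes on $Z$.

\begin{lem}
\label{l:red}
There are polynomials $g_a\in\FF[X]$, $a\in\ZZ_q$, of degree at most $D-1$, such that $\overline F(a,j)=g_a(j)$. Any $r$ consecutive polynomials $g_a$ span the space $W:=\operatorname{span}\{g_a:a\in\ZZ_q\}$.
\end{lem}

\begin{proof}
Every function $\ZZ_p\to\FF$ is given by a unique polynomial of degree less than $p$, and this defines $g_a$. Let $\sigma$ and $\tau$ be the shifts $a\mapsto a+1$ and $j\mapsto j+1$. Since $F\in V(S,S')$,
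\begin{equation}
\label{eq:rec}
\prod_{s\in S}(\sigma-e(s/q))F=0,\qquad \prod_{s'\in S'}(\tau-e(s'/p))F=0.
\end{equation}
Both operators have coefficients in $\mathcal O$, so both identities can be reduced.

In characteristic $p$ the only $p$-th root of unity is $1$. The second identity therefore gives $(\tau-1)^Dg_a=0$. On non-constant polynomials of degree less than $p$, the operator $\tau-1$ lowers the degree by exactly one. Thus $\deg g_a\le D-1$.

The first identity in \eqref{eq:rec} reduces to a monic linear recurrence of order at most $r$ for the sequence $a\mapsto g_a$. So $r$ consecutive terms span all the later ones, and by periodicity they span $W$.
\end{proof}

\subsection{The Casorati determinant}

Put $d=\dim W$, so that $1\le d\le r$. For a basis $w_1,\dots,w_d$ of $W$ define
\begin{equation}
\label{eq:cas}
\mathcal C(X):=\det\big(w_l(X+i)\big)_{1\le l\le d,\ 0\le i<d}\in\FF[X].
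\end{equation}
A change of basis multiplies $\mathcal C$ by a non-zero constant.

\begin{lem}
\label{l:cas}
The polynomial $\mathcal C$ is non-zero, and $\deg\mathcal C\le d(D-1)$.
\end{lem}

\begin{proof}
The bound on the degree follows from Lemma \ref{l:red}. Choose a basis of monic polynomials of degrees $n_1<\dots<n_d<p$. Column operations replace $w_l(X+i)$ in \eqref{eq:cas} by
\[
(\tau-1)^iw_l(X)=n_l(n_l-1)\cdots(n_l-i+1)X^{n_l-i}+\text{terms of lower degree},
\]
where both sides are zero if $i>n_l$. Hence the coefficient of $X^{\sum n_l-d(d-1)/2}$ in $\mathcal C$ is
\[
\det\big(n_l(n_l-1)\cdots(n_l-i+1)\big)_{l,i}=\prod_{l<l'}(n_{l'}-n_l).
\]
This is non-zero in $\FF$, because $0<n_{l'}-n_l<p$.
\end{proof}

\subsection{Counting zeros}

Fix $m$. By Lemma \ref{l:red} there is a set $B_m\subset I_m$ such that $(g_a)_{a\in B_m}$ is a basis of $W$. We compute $\mathcal C$ in this basis.

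Suppose that $a\in B_m$ and $(a,j)\in Z^\circ$. Since $d\le r$, we have $g_a(j+i)=0$ for $0\le i<d$. So every entry in the row of $g_a$ is divisible by $X-j$. The order of vanishing of $\mathcal C$ at $j$ therefore satisfies
\[
\operatorname{ord}_j\mathcal C\ge d-\#\{a\in B_m:(a,j)\notin Z^\circ\}.
\]
We use this for $j\in A_m$ and sum over $j$ and $m$. By \eqref{eq:hyp},
\[
\deg\mathcal C\ge dp-\sum_{m=1}^M\sum_{a\in B_m}\#\{j\in A_m:(a,j)\notin Z^\circ\}\ge dp-d(p-D)=dD.
\]
This contradicts Lemma \ref{l:cas}, and Proposition \ref{p:disc} is proved.

\section{Pointwise observability}
\label{ob}

On the way to Theorem \ref{th:obs} we prove a uniqueness statement on cosets for a single sifted set. For $\Lambda\subset\ZZ$, let $V_Q(\Lambda)$ be the span of the functions $k\mapsto e(\lambda k/Q)$ on $\ZZ_Q$, with $\lambda\in\Lambda$. It depends only on $\Lambda_Q$. For $t\in\TT$ put
\begin{equation}
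\label{eq:Zt}
Z_t:=\{k\in\ZZ_Q:t+k/Q\in E\}.
\end{equation}

\begin{prop}
\label{p:coset}
Let $\Lambda$ be sifted, $|E|>0$ and $\varepsilon>0$. There exist $Q$ and a measurable set $G_0$ with $|G_0|>1-\varepsilon$ having the following property. For all $t\in G_0$ and $n\in\ZZ$, the only element of $V_Q(\Lambda\cup\{n\})$ which vanishes on $Z_t$ is zero.
\end{prop}

The extra frequency $n$ will be used in \S\ref{un} to treat finite unions.

\subsection{Sampling on cosets}

We take $Q=qp$. The modulus $q$ is adapted to a point of density of $E$, and the prime $p$ is much larger.

\begin{proof}[Proof of Proposition \ref{p:coset}]
Let $c$ be as in \eqref{eq:sift} and let $\mathcal P$ be the corresponding infinite set of primes. By the Lebesgue density theorem there are an integer $M\ge3$ and an arc $J=[x,x+2/M]$ such that
\begin{equation}
\label{eq:J}
|J\setminus E|\le\frac c{4M}.
\end{equation}
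If $q$ is a product of $\nu$ distinct primes from $\mathcal P$, then $|\Lambda_q|\le(1-c)^\nu q$. We fix such a $q$, with $\nu$ so large that
\begin{equation}
\label{eq:r}
r:=|\Lambda_q|+1\le q/M.
\end{equation}
For $p\in\mathcal P$ with $p\nmid q$ and $p\ge2/c$ we have
\begin{equation}
\label{eq:D}
D:=|\Lambda_p|+1\le(1-c/2)p.
\end{equation}

To choose $p$, define
\[
E_p:=\bigcap_{0\le i<r}(E-i/p),\qquad H_p:=J\setminus E_p,\qquad R_ph(t):=\frac1p\sum_{j\in\ZZ_p}h(t+j/p).
\]
Translations are continuous in $L^1$ and $r$ is fixed, so $\one_{H_p}\to\one_{J\setminus E}$ in $L^1$ as $p\to\infty$. The operators $R_p$ are contractions of $L^1$, and $R_ph=\int h$ if $h$ is a trigonometric polynomial of degree less than $p$. It follows that $R_p\one_{H_p}$ converges in $L^1$ to the constant $|J\setminus E|$. By \eqref{eq:J}, the measure of
\begin{equation}
\label{eq:G0}
G_0:=\Big\{t:R_p\one_{H_p}(t+a/q)\le\frac c{2M}\ \text{ for all }a\in\ZZ_q\Big\}
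\end{equation}
tends to $1$. We fix $p$ as in \eqref{eq:D} with $|G_0|>1-\varepsilon$.

Let $t\in G_0$ and $n\in\ZZ$. We identify $\ZZ_Q$ with $\ZZ_q\times\ZZ_p$ by $k/Q\equiv a/q+j/p\pmod1$. Then $V_Q(\Lambda\cup\{n\})\subset V(S,S')$, where $S$ and $S'$ are the images of $\Lambda\cup\{n\}$ modulo $q$ and $p$. We have $|S|\le r$ and $|S'|\le D$. For $Z=Z_t$,
\[
Z^\circ=\{(a,j):t+a/q+j/p\in E_p\}.
\]

It remains to verify \eqref{eq:hyp}. For $1\le m\le M$ choose an integer $b_m$ with
\[
t+\frac{b_m}q+\frac{m-1}M\in\Big[x,x+\frac1q\Big)\pmod1,
\]
and put
\[
A_m:=\Big\{j\in\{0,\dots,p-1\}:\frac{m-1}M\le\frac jp<\frac mM\Big\},\qquad I_m:=\{b_m,\dots,b_m+r-1\}.
\]
If $a\in I_m$ and $j\in A_m$, then $t+a/q+j/p$ lies in $[x,x+r/q+1/M]$, which is contained in $J$ by \eqref{eq:r}. If in addition $(a,j)\notin Z^\circ$, this point lies in $H_p$. Hence \eqref{eq:G0} gives
\[
\#\{j\in A_m:(a,j)\notin Z^\circ\}\le p\,R_p\one_{H_p}(t+a/q)\le\frac{cp}{2M},\qquad a\in I_m.
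\]
The left side of \eqref{eq:hyp} is therefore at most $cp/2$, which is at most $p-D$ by \eqref{eq:D}. Proposition \ref{p:disc} now applies.
\end{proof}

\subsection{Finite unions}
\label{un}

The function $S^E_Qf$ in \eqref{eq:S} is $1/Q$-periodic, and it can only increase when $Q$ is replaced by a multiple. Both facts are used below.

\begin{proof}[Proof of Theorem \ref{th:obs}]
The norm estimate follows from \eqref{eq:obs} by the triangle inequality. We prove \eqref{eq:obs} by induction on the number of sifted sets, starting from the empty spectrum. So assume that the theorem holds for $\Gamma$, for all $E$ and $\varepsilon$, and let $\Lambda$ be sifted. Let $\spec f\subset\Gamma\cup\Lambda$. None of the sets and constants below depends on $f$.

We may assume that $\varepsilon<1$. Take $Q$ and $G_0$ from Proposition \ref{p:coset}, with $|G_0|>1-\varepsilon/2$. The set $Z_t$ takes finitely many values, so there is $Z\subset\ZZ_Q$ for which
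\[
T:=\{t\in G_0:Z_t=Z\}
\]
has positive measure.

Let $n\in\ZZ_Q\setminus\Lambda_Q$. The character $k\mapsto e(nk/Q)$ does not belong to $V_Q(\Lambda)$. By Proposition \ref{p:coset} it does not agree on $Z$ with any element of $V_Q(\Lambda)$. Hence there are numbers $\gamma_{n,k}$, $k\in Z$, such that
\[
\mu_n(\lambda):=\sum_{k\in Z}\gamma_{n,k}\,e(\lambda k/Q)
\quad\text{satisfies}\quad \mu_n|_\Lambda=0,\quad \mu_n(n)=1.
\]
Put $h_n(t):=\sum_{k\in Z}\gamma_{n,k}f(t+k/Q)$. Then $\widehat h_n=\mu_n\widehat f$, so $\spec h_n\subset\Gamma$. By the definition of $T$, we also have $|h_n|\le CS^E_Qf$ on $T$.

We apply the induction hypothesis with $T$ in place of $E$. It gives an integer $Q'$, which we may take to be a multiple of $Q$, and a set $G_1$ with $|G_1|>1-\varepsilon/(2Q)$, such that
\begin{equation}
\label{eq:hn}
|h_n(t)|\le CS^T_{Q'}h_n(t)\le C'S^E_{Q'}f(t),\qquad t\in G_1,\quad n\in\ZZ_Q\setminus\Lambda_Q.
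\end{equation}
Define
\[
G:=G_0\cap\bigcap_{k\in\ZZ_Q}(G_1-k/Q),\qquad\text{so that }|G|>1-\varepsilon.
\]

Let $f_{[n]}$ be the part of $f$ with frequencies congruent to $n$ modulo $Q$. For $n\notin\Lambda_Q$, the equality $\mu_n(n)=1$ gives
\[
f_{[n]}(t)=\frac1Q\sum_{k\in\ZZ_Q}e(-nk/Q)\,h_n(t+k/Q).
\]
Since $|f_{[n]}|$ is $1/Q$-periodic, \eqref{eq:hn} shows that
\begin{equation}
\label{eq:fn}
|f_{[n]}(t+k/Q)|\le C'S^E_{Q'}f(t),\qquad t\in G,\quad k\in\ZZ_Q,\quad n\notin\Lambda_Q.
\end{equation}

For the remaining part $f^*:=f-\sum_{n\notin\Lambda_Q}f_{[n]}$, the function $k\mapsto f^*(t+k/Q)$ belongs to $V_Q(\Lambda)$. For $t\in G_0$, restriction to $Z_t$ is injective on this finite dimensional space, and only finitely many sets $Z_t$ occur. Together with \eqref{eq:fn} this gives
\[
|f^*(t)|\le C\sum_{k\in Z_t}|f^*(t+k/Q)|\le C''S^E_{Q'}f(t),\qquad t\in G.
\]
Adding \eqref{eq:fn} with $k=0$, we obtain \eqref{eq:obs} for $\Gamma\cup\Lambda$, with $Q'$ in place of $Q$.
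\end{proof}

\section{Polynomial spectra: proofs of Theorems \ref{th:01} and \ref{th:null}}
\label{pr}

We begin by checking that polynomial values are sifted. This is well known, and a sharper bound is due to Wan \cite{Wa}. We include a short proof.

\begin{lem}
\label{l:poly}
Let $P\in\ZZ[x]$ have degree $k\ge2$. Let $p\equiv1\pmod k$ be a prime which does not divide the leading coefficient of $P$. Then $P$ omits at least $p/(2k)$ classes modulo $p$. In particular, by Dirichlet's theorem, $P(\ZZ)$ is sifted.
\end{lem}

\begin{proof}
Put $m=(p-1)/k<p-1$, and let $N(y)$ be the number of $x\in\ZZ_p$ with $P(x)=y$. In $\ZZ_p$, the sum $\sum_xx^l$ equals $0$ for $0\le l<p-1$ and equals $-1$ for $l=p-1$. Therefore
\[
\sum_y(N(y)-1)y^i=\sum_xP(x)^i-\sum_yy^i
\]
is zero in $\ZZ_p$ for $0\le i<m$, and non-zero for $i=m$.

Suppose that $N(y)\ne1$ for at most $m$ values of $y$. The equations with $i<m$ then form a Vandermonde system and give $N\equiv1\pmod p$, which contradicts the case $i=m$. So $N(y)\ne1$ for at least $m+1\ge p/k$ values of $y$. Since $\sum_y(N(y)-1)=0$ in $\ZZ$, we have $N(y)=0$ for at least half of them.
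\end{proof}

\begin{proof}[Proof of Theorem \ref{th:01}]
Let $E$ be the set on which $(f_N)$ converges, and suppose that $|E|>0$. Given $\varepsilon>0$, Theorem \ref{th:obs} shows that for all $N$ and $N'$,
\[
|f_N(t)-f_{N'}(t)|\le C\sum_{k\in Z_t}|f_N(t+k/Q)-f_{N'}(t+k/Q)|,\qquad t\in G.
\]
The sum is finite, and it involves only points of $E$ which do not depend on $N$ or $N'$. Thus $(f_N(t))$ is a Cauchy sequence for every $t\in G$. This means that $G\subset E$, so $|E|>1-\varepsilon$. As $\varepsilon$ is arbitrary, $|E|=1$.

The other two sets are treated in the same way, by applying \eqref{eq:obs} to $f_N$ itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:null}]
By Lemma \ref{l:poly} and Theorem \ref{th:01}, the partial sums $f_N$ tend to zero almost everywhere. Fix $n\ge1$ and a prime $p\equiv3\pmod4$ not dividing $n$. Then $n^k$ is a non-zero square modulo $p$, while no number $-m^k$ is. Hence, for almost every $t$,
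\[
\sum_{\substack{1\le m\le N\\ m^k\equiv n^k\ (p)}}a_me(m^kt)=\frac1p\sum_{j\in\ZZ_p}e(-n^kj/p)\,f_N(t+j/p)\longrightarrow0.
\]
So the power series $\sum_{m^k\equiv n^k\ (p)}a_mz^{m^k}$ converges to zero at almost every point of the unit circle. By the Abel--Stolz theorem, its sum is holomorphic in the disc and has non-tangential limit zero at those points.

The Luzin--Privalov theorem states that a holomorphic function in the disc with zero non-tangential limits on a set of positive measure vanishes identically \cite[Chapter XIV]{Zy}. Hence $a_n=0$. Changing $t$ to $-t$ gives $b_n=0$, and then $a_0=0$.
\end{proof}

Finally we determine when the exceptional set in Theorem \ref{th:obs} can be removed. Recall that $\Lambda$ is a $\Lambda(2)$ set if $\|f\|_{L^2}\le B\|f\|_{L^1}$ for some $B$ and all trigonometric polynomials $f$ with $\spec f\subset\Lambda$.

\begin{prop}
\label{p:L2}
For an admissible set $\Lambda$ the following are equivalent.
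\begin{enumerate}
\item $\Lambda$ is a $\Lambda(2)$ set.
\item For every $E$ with $|E|>0$ there is $C$ such that $\|f\|_{L^2(\TT)}\le C\|f\|_{L^2(E)}$ for all trigonometric polynomials $f$ with $\spec f\subset\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (1), and apply Theorem \ref{th:obs} with $\varepsilon=1/(4B^2)$. Then
\[
\|f\|_{L^2}\le B\|f\|_{L^1(G)}+B\varepsilon^{1/2}\|f\|_{L^2}\le BCQ\|f\|_{L^1(E)}+\tfrac12\|f\|_{L^2},
\]
and (2) follows.

If (1) fails, choose $f_N$ with $\|f_N\|_{L^2}=1$ and $\|f_N\|_{L^1}\le4^{-N}$. The set $E=\bigcap_{N\ge2}\{|f_N|\le2^{-N}\}$ has measure at least $1/2$, and $\|f_N\|_{L^2(E)}\to0$. So (2) fails.
\end{proof}

\section*{Appendix}
\refstepcounter{section}
\renewcommand{\thesection}{A}

To prove Theorem \ref{th:ex} we modify a set repeatedly. Each step changes the set very little and removes a fixed proportion of the remaining residue classes from its spectrum. We write $\ell\,\|\,n$ if $\ell\mid n$ and $\ell^2\nmid n$.

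\begin{lem}
\label{l:step}
Let $f$ be the indicator function of a measurable subset of $\TT$, let $q\ge1$ and let $\eta>0$. There are a finite set $\mathcal L$ of odd primes not dividing $q$, with $\sum_{\ell\in\mathcal L}1/\ell\ge1$, and an indicator function $g$ such that
\[
\|g-f\|_{L^1}<\eta,\qquad \spec g\subset\spec f+q\ZZ,
\]
and $\widehat g(n)=0$ whenever $\ell\,\|\,n$ for some $\ell\in\mathcal L$.
\end{lem}

\begin{proof}
Let $Y>q+2$ be large, and let $\mathcal L$ be a finite set of primes exceeding $Y$ with $\sum1/\ell\ge1$. Put $L=\prod_{\ell\in\mathcal L}\ell$ and
\[
\mathcal D:=\Big\{\sum_{\ell\in\mathcal L}\frac{j_\ell}{\ell^2}:j_\ell\in\ZZ,\ |j_\ell|<\frac\ell2\Big\}.
\]
The $L$ elements of $\mathcal D$ are distinct modulo $L^{-1}\ZZ$, so they represent all the classes of $L^{-2}\ZZ/L^{-1}\ZZ$. The same is true of $q\mathcal D$, since $q$ is coprime to $L$. For $s\in\TT$ define
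\[
B_s:=s+\{t\in\TT:qt\in[0,L^{-2})+L^{-1}\ZZ\}.
\]
This set is $1/q$-periodic and has measure $1/L$, and its translates $B_s+\delta$, $\delta\in\mathcal D$, partition $\TT$. Hence
\[
g_s(t):=\sum_{\delta\in\mathcal D}(\one_{B_s}f)(t-\delta)
\]
is an indicator function. Its Fourier coefficients are
\[
\widehat g_s(n)=\widehat{\one_{B_s}f}(n)\prod_{\ell\in\mathcal L}\ \sum_{|j|<\ell/2}e(-nj/\ell^2).
\]
The first factor vanishes outside $\spec f+q\ZZ$, by the periodicity of $B_s$. The factor indexed by $\ell$ vanishes if $\ell\,\|\,n$.

It remains to choose $s$. We have $\|g_s-f\|_{L^1}=\sum_\delta\int_{B_s}|f(t)-f(t+\delta)|\,dt$, and so
\begin{equation}
\label{eq:avg}
\int_\TT\|g_s-f\|_{L^1}\,ds=\frac1L\sum_{\delta\in\mathcal D}\|f-f(\cdot+\delta)\|_{L^1}.
\end{equation}
A uniformly chosen $\delta\in\mathcal D$ is a sum of independent centred variables bounded by $1/(2\ell)$. Its second moment is at most $\sum_{\ell>Y}1/(4\ell^2)$, which tends to zero as $Y\to\infty$. Since translations are continuous in $L^1$, the right side of \eqref{eq:avg} is less than $\eta$ for large $Y$. We then take $g=g_s$ for a suitable $s$.
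\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
Start with $f_0=\one_{[0,1/2]}$ and $q_0=1$. Given $f_{i-1}$ and $q_{i-1}$, apply Lemma \ref{l:step} with $\eta=2^{-i-2}$ to obtain $\mathcal L_i$ and $f_i$, and put $q_i=q_{i-1}\prod_{\ell\in\mathcal L_i}\ell^2$.

For $\ell\in\mathcal L_1\cup\dots\cup\mathcal L_i$, the condition $\ell\,\|\,n$ depends only on $n$ modulo $q_i$. So the later steps preserve the vanishing of the corresponding Fourier coefficients. The functions $f_i$ converge in $L^1$ to an indicator function $\one_A$ with $1/4\le|A|\le3/4$. The set $\Lambda=\spec\one_A$ contains no $n$ such that $\ell\,\|\,n$ for some $\ell\in\bigcup_i\mathcal L_i$. By the Chinese remainder theorem,
\[
\frac{|\Lambda_{q_i}|}{q_i}\le\prod_{\ell\in\mathcal L_1\cup\dots\cup\mathcal L_i}\Big(1-\frac{\ell-1}{\ell^2}\Big)\le e^{-i/2},
\]
which gives \eqref{eq:buck}.

The Fej\'er means $\sigma_N$ of $\one_A$ have spectra in $\Lambda$ and converge to $\one_A$ almost everywhere. Up to a null set, the sequence $(-1)^N\sigma_N$ therefore converges exactly on $\TT\setminus A$. So the conclusion of Theorem \ref{th:01} fails for $\Lambda$. The conclusion of Theorem \ref{th:obs} fails as well, since it implies that of Theorem \ref{th:01}.
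\end{proof}

\end{document}
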